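# Taylor constraints in time polynomial in the domain size, and a dichotomy for the Chinese Remainder problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve constraint satisfaction problems over a given finite idempotent Taylor algebra in time polynomial in both the instance and the algebra. The algorithms of Bulatov and Zhuk are polynomial only when the domain is fixed. It follows that all finite-domain CSPs on the tractable side of the dichotomy can be solved with one absolute exponent. We do not use the CSP dichotomy theorem, so we also obtain a new proof of its tractability half. As an application, we determine the complexity of recognizing Chinese Remainder tuples of congruences in every locally finite variety of finite signature.

## 1. Introduction

Congruences $\theta_1,\dots,\theta_k$ of an algebra $A$ form a *Chinese Remainder tuple* if, whenever $(a_i,a_j)\in\theta_i\vee\theta_j$ for all $i,j$, some $a\in A$ satisfies $(a,a_i)\in\theta_i$ for all $i$. Let CRT be the problem of deciding this for a finite algebra.

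Campercholi, Castaño and Zigarán [10] proved that CRT is coNP-complete. They gave polynomial algorithms for vector spaces, distributive nearlattices and dual discriminator varieties. They also classified the varieties generated by a two-element algebra, except for semilattices, which they left open.

The compatible tuples $(a_1,\dots,a_k)$ are the solutions of a constraint satisfaction problem (CSP) whose domain $A$ is part of the input. The dichotomy theorem of Bulatov [8] and Zhuk [18] gives polynomial time for every *fixed* domain with a Taylor polymorphism. Their algorithms recurse on smaller domains, and their running time bounds are exponential in the domain size [4, Introduction]. Supplying the operation does not remove this recursion. (A footnote in [6] calls them semiuniform because they work once the operation is supplied, but that paper also records their superpolynomial dependence on the template.)

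Algorithms polynomial in the domain size were known for special classes, such as a given Mal'cev operation [9] and bounded width [1]. We obtain one for all Taylor algebras.

**Theorem 1.** There is a deterministic polynomial-time algorithm for the following problem. The input consists of finite idempotent algebras $D_y$ $(y\in V)$ of the same signature, given by tables, and constraints $R_{xy}\le D_x\times D_y$. The algebras are promised to have a common Taylor term, which need not be supplied. The algorithm finds an assignment satisfying all constraints, or reports that there is none.

A *Siggers operation* satisfies $s(a,r,e,a)=s(r,a,r,e)$. A finite structure with no Siggers polymorphism has an NP-complete CSP (see [6]).

**Corollary 2.** Let finite relational structures be given by lists of tuples.

1. Given $\mathbb A$, $\mathbb B$ and a Siggers polymorphism of $\mathbb B$, one can decide in polynomial time whether there is a homomorphism $\mathbb A\to\mathbb B$.
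2. There is an absolute constant $C$ such that, for every $\mathbb B$ with a Siggers polymorphism, $\mathrm{CSP}(\mathbb B)$ is solvable in time $O(n^C)$.
3. If the Siggers polymorphism is only promised to exist, the problem in (1) is fixed-parameter tractable in $|B|$.

In the terminology of [11], part (1) is a semiuniform polynomial-time algorithm. We do not solve the fully uniform problem [18, Problem 1], which asks for polynomial time when no operations are supplied.

**Theorem 3.** Let $\mathcal U$ be a variety of finite signature.

1. If $\mathcal U$ has a Taylor term, then CRT restricted to $\mathcal U$ is in P. The same holds if $\mathcal U$ is idempotent and each finite member has a Taylor term.
2. If some finite member of $\mathcal U$ has no Taylor term, then CRT restricted to $\mathcal U$ is coNP-complete.

These cases cover all idempotent varieties. They also cover all locally finite varieties, since a Taylor term of the two-generated free algebra is one for the variety. In particular, CRT is in P for semilattices, which answers the question of [10], and for all lattices, groups and rings.

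### Method and credits

We relax solutions to *formal solutions*, whose values lie in free Mal'cev algebras. They appear only in the analysis. The proof has three parts.

- If every locally consistent tuple extends to a formal solution, an actual solution can be computed (Sections 3–5).
- For a minimal set of constraints where this fails, the extendable tuples are a union of classes of a commutator congruence (Section 6). They can therefore be computed, and the other tuples deleted.
- Failure can be detected using polynomially many congruences (Sections 7–8).

Section 3 is modelled on Zhuk's strong subalgebras [19, 20], Brady's stable subalgebras [7] and Bulatov's rectangularity results [8]. Lemma 3.1 comes from the theory of minimal Taylor algebras [2]. Formal solutions are close to the free structures of [3]. Polynomial retractions come from [13, 16], and the assembly of a Mal'cev operation from local ones follows [14]. Section 7 imitates Baer's analysis of primitive groups. The hardness gadget adapts that of [10].

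## 2. Conventions and cited results

Algebras are finite. They are idempotent except in Section 9 and for the auxiliary algebras built in Sections 4, 6 and 7. A *polynomial* is a term operation with constants.

A *Taylor term* is an idempotent term $t$ that satisfies, for each $i$, an identity $t(\dots)=t(\dots)$ in variables $x,y$ whose two sides differ in position $i$. A *Mal'cev operation* satisfies $m(x,y,y)=m(y,y,x)=x$.

A nonempty subuniverse $B\le A$ is *3-absorbing* if some ternary term takes a value in $B$ whenever at least two arguments are in $B$. This property passes to images and preimages under surjective homomorphisms. We call $A$ *absorption-free* if it has no proper 3-absorbing subuniverse.

A subdirect relation $R\le A\times S$ is *linked* if its bipartite graph is connected. The components of this graph induce a congruence on $S$. So if $S$ is simple, $R$ is linked or is the graph of a homomorphism $A\to S$.

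The commutator $[\alpha,\beta]$ is the least congruence $\delta$ such that
$$p(a,\mathbf b)\mathrel\delta p(a,\mathbf b')\ \Longrightarrow\ p(a',\mathbf b)\mathrel\delta p(a',\mathbf b')$$
for all polynomials $p$, all $a\mathrel\alpha a'$ and all tuples $\mathbf b\mathrel\beta\mathbf b'$. It is monotone, lies below $\alpha\cap\beta$, and is computable in polynomial time by closure in $A^4$. In an algebra with a Mal'cev term it is symmetric and distributes over joins [12]. An algebra is *abelian* if $[1,1]=0$.

Theorem 1 uses five further known results.

- **(F1)** An idempotent Taylor algebra $A$ has a cyclic term of every prime arity greater than $|A|$ [5].
- **(F2)** If $A,B$ are absorption-free idempotent algebras with a common Taylor term, then every linked subdirect $R\le A\times B$ equals $A\times B$. This is the absorption theorem [5] in Zhuk's refined form; see [2], [7] and [19, Corollary 6.11.1].
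- **(F3)** Suppose $[\lambda,\lambda]=0$ in a finite Taylor algebra. Then each $\lambda$-class, with any choice of zero, is an abelian group in which $x-y+z$ is given by a term. Every polynomial is affine on each product of $\lambda$-classes [13, Chapters 7 and 9], [15].
- **(F4)** Given a CSP instance and a Mal'cev operation preserving its constraints, one can find a solution, or report that none exists, in time polynomial in the instance and the domain [9]. Variables with different domains are handled by taking a disjoint union.
- **(F5)** Given matrices acting on $\mathbb F_q^n$, with $q$ prime, a composition series can be computed deterministically in time polynomial in the input size and $q$ [17].

## 3. Stable points

Nothing in this section is computed by the algorithm.

Let $D$ be the product of the input algebras, and let $p>|D|$ be an odd prime. By (F1), choose a $p$-ary cyclic term operation $c$ of $D$ whose generated clone is minimal among all such choices. Let $\mathcal K$ be the class of finite algebras in the variety generated by $(D;c)$. In this section all algebras belong to $\mathcal K$. Later, the word "stable" refers to the $c$-reduct.

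**Lemma 3.1.** One ternary term $f$ witnesses every 3-absorption in $\mathcal K$.

*Proof.* Write $p=2k+1$ and put $f(x,y,z)=c(x,\dots,x,y,\dots,y,z)$, with $k$ copies each of $x$ and $y$. Let $g$ witness that $B$ 3-absorbs $A$.

The $p$-ary Boolean majority function is a composition of ternary majorities. The same composition of $g$ is a $p$-ary term whose value is in $B$ whenever most arguments are. Applying $c$ to its $p$ cyclic shifts gives a cyclic term $c'$ with the same property. Thus $c'$ preserves $(B\times A)\cup(A\times B)$. By minimality $c$ is a term in $c'$, so $c$ preserves this relation too.

If two arguments of $f$ are in $B$, the corresponding $p$-tuple has $k+1$ cyclically consecutive entries in $B$. In each position, this tuple or one suitable shift of it has an entry in $B$. Since $c$ takes the same value on both, that value is in $B$. ∎

We will use the following consequence.

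**(P)** If $C$ 3-absorbs $A$ and $r,r'\in C$ are related by $\alpha\vee\beta$, then they are related by $\alpha|_C\vee\beta|_C$.

Indeed, as $z$ runs along an $\alpha,\beta$-path from $r$ to $r'$, the elements $f(z,r,r)$, then $f(r',z,r)$, then $f(r',r',z)$ form such a path inside $C$.

A *step* in $A$ is a subuniverse of one of two types:

- **(a)** a 3-absorbing subuniverse, possibly $A$ itself;
- **(q)** a fibre of a homomorphism $h$ from $A$ onto a simple absorption-free algebra $S$ with $|S|\ge2$.

A *chain* is a sequence $A=C_0\supseteq\dots\supseteq C_n$ in which each term is a step in the preceding one. We then write $C_n\lll A$. An element $a$ is an *endpoint* if $\{a\}\lll A$. It is *stable* if it is the image of an endpoint under a surjective homomorphism from some member of $\mathcal K$.

Chains pull back along surjective homomorphisms. Every nontrivial algebra has a proper step, as one sees by passing to a simple quotient. Hence every $C\lll A$ contains an endpoint of $A$.

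**Lemma 3.2.** Let $A=B_0\supseteq\dots\supseteq B_n$ be a chain, and let $C\lll A$ meet $B_n$. Then the sets $C\cap B_j$ form a chain in $C$. A step of type (a) keeps its type. A step of type (q) either becomes an equality or keeps its type, with the restricted map.

*Proof.* By induction over the grid of intersections of the two chains, it suffices to treat two single steps $B,C$. The claim is clear if $B$ has type (a).

Let $B$ be a fibre of $h:A\to S$. We must show that $h(C)$ is $S$ or a singleton. If $C$ has type (a), then $h(C)$ is 3-absorbing, so it is $S$. If $C$ is a fibre of $h':A\to S'$, the image of $A$ in $S'\times S$ is the graph of a homomorphism or is linked. In the second case it is the whole product by (F2). ∎

**Lemma 3.3.**

1. Surjective homomorphisms map stable points to stable points.
2. Let $h_i:A\to A_i$ be finitely many surjective homomorphisms, and let $t_i\in A_i$ be stable. If $\bigcap_i h_i^{-1}(t_i)$ is nonempty, it contains a stable point of $A$.
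3. If $E\le A$ contains all stable points of $A$, they are stable in $E$.
4. Every point of an abelian algebra is stable.

*Proof.* Part (1) is immediate.

(2) Choose surjections $g_i:B_i\to A_i$ and endpoints $b_i^*$ with $g_i(b_i^*)=t_i$. The algebra
$$A'=\{(a,(b_i)_i): g_i(b_i)=h_i(a)\text{ for all }i\}\tag{3.1}$$
projects onto $A$ and onto each $B_i$. So each set $\{b_i=b_i^*\}$ is $\lll A'$. Their intersection is nonempty, and by Lemma 3.2 it contains an endpoint of $A'$. Project it to $A$.

(3) Let $g:B\to A$ be surjective. Then $g^{-1}(E)$ contains all endpoints of $B$. Intersecting a chain of $B$ with $g^{-1}(E)$ gives a chain. For a step of type (q), the map remains surjective because each of its fibres contains an endpoint.

(4) By (F3), the algebra and all quotients of its subalgebras are affine. In such an algebra, a 3-absorbing subuniverse may be taken to be a subgroup. It then contains every $a=f(a,0,0)+f(0,a,0)+f(0,0,a)$. So these algebras are absorption-free, and steps of type (q) reach every point. ∎

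**Lemma 3.4.** Let $R\le A\times S$ be subdirect and linked, with $S$ absorption-free. If $a\in A$ is stable, then $\{a\}\times S\subseteq R$.

*Proof.* After pulling back, assume that $a$ is an endpoint. It suffices to show that $R\cap(C\times S)$ is subdirect and linked for each step $C$ in $A$.

For type (a), its projection to $S$ is 3-absorbing, hence all of $S$. It is linked by (P), applied to $R$ and the two projection kernels.

Repeating steps of type (a) gives an absorption-free $C_0\lll A$, and $C_0\times S\subseteq R$ by (F2). The map of a step $C$ of type (q) remains surjective on $C_0$, so $C$ meets $C_0$. Thus an element of $C$ is adjacent to all of $S$, which proves the claim. ∎

Given congruences $\alpha,\beta$, call $A$ *tied* if all its endpoints lie in one class of $\alpha\vee\beta$. For a subalgebra we use the restrictions of $\alpha$ and $\beta$.

**Lemma 3.5.** Let $A$ be tied. Let $C$ be a step of type (a), or a step of type (q) with $\alpha\subseteq\ker h$. Then $C$ is tied. In the second case, $C$ meets the $\beta$-class of every endpoint of $A$.

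*Proof.* Endpoints of $C$ are endpoints of $A$, so type (a) follows from (P).

For type (q), each fibre of $h:A\to S$ contains an endpoint. Since $A$ is tied, $\beta\not\subseteq\ker h$. Thus the image of $A$ in $(A/\beta)\times S$ is linked, and Lemma 3.4 gives the last assertion.

Put $\tau=\{(a/\beta,a'/\beta):a\mathrel\alpha a'\}$, a reflexive subalgebra of $(A/\beta)^2$. The subdirect relation
$$\{((a/\beta,a'/\beta),h(a)):a\mathrel\alpha a'\}\le\tau\times S$$
is also linked. By Lemma 3.4, each stable element of $\tau$ is represented by a pair $a\mathrel\alpha a'$ inside $C$.

Let $r,r'$ be endpoints of $C$. The stable points $r/\beta$ and $r'/\beta$ are joined by a $\tau$-walk of some length $n$. Apply Lemma 3.3(2) to the algebra of $\tau$-walks of length $n$. It gives a stable walk with the same ends. Each edge of this walk is stable in $\tau$, and so is represented inside $C$. The representatives connect $r$ to $r'$ inside $C$. ∎

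**Proposition 3.6.** Let $I=I_1\sqcup I_2$ be finite. For $i\in I$, let $h_i:A\to A_i$ be a surjective homomorphism and let $t_i\in A_i$ be stable. Put $\alpha=\bigcap_{i\in I_1}\ker h_i$ and $\beta=\bigcap_{i\in I_2}\ker h_i$. Suppose that:

- the fibres $h_i^{-1}(t_i)$ meet pairwise;
- there is $(u,v)\in\alpha\vee\beta$ with $h_i(u)=t_i$ for $i\in I_1$ and $h_i(v)=t_i$ for $i\in I_2$.

Then all the fibres have a common point.

*Proof.* Let $h_0:A\to A/(\alpha\vee\beta)$ be the quotient map and put $t_0=h_0(u)$. The class $u/\alpha$ contains a stable point by Lemma 3.3(2), so $t_0$ is stable.

Form $A'$ as in (3.1), with index set $I\cup\{0\}$, and put $K=\{b_0=b_0^*\}\lll A'$. Let $\alpha'$ and $\beta'$ be the congruences of agreement on the coordinates in $I_1$ and $I_2$, respectively. Two elements of $K$ over the same $a$ are related by $\alpha'\circ\beta'$ inside $K$. Elements of $h_0^{-1}(t_0)$ related by $\alpha$ have lifts in $K$ related by $\alpha'$, and likewise for $\beta$. Hence $K$ is tied.

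For $i\in I$, the set $\{b_i=b_i^*\}$ ends a chain pulled back from $B_i$. These sets meet pairwise. Some $u'\in K$ lies in all those indexed by $I_1$, and some $v'\in K$ lies in all those indexed by $I_2$.

Suppose the sets have no common point in $K$. Shorten the chains as much as possible while their last terms $C_i$ still have no common point in $K$. Let $I'$ index the chains that retain a step. Since $K$ meets each $C_i$, we have $|I'|\ge2$. For $i\in I'$, let $C_i^-$ be the term preceding $C_i$. By minimality we can choose
$$a_i\in K\cap C_i^-\cap\bigcap_{j\ne i}C_j.$$

*Case 1: some last step has type (q).* Say its index is $i\in I_1$. Put
$$Y=K\cap C_i^-\cap\bigcap_{j\in I_1\setminus\{i\}}C_j,\qquad Z=Y\cap\bigcap_{j\in I_2}C_j.$$
By Lemmas 3.2 and 3.5, $Y$ is tied. The set $Y\cap C_i$ contains $u'$ and misses $Z$, which contains $a_i$. So it is a step of type (q) in $Y$. Since $Z\lll Y$, the set $Z$ contains an endpoint of $Y$. It also contains that endpoint's $\beta'$-class in $Y$. By Lemma 3.5, $Z$ meets $C_i$, a contradiction.

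*Case 2: all last steps have type (a), and $|I'|\ge3$.* For distinct $i,j,l\in I'$, the element $f(a_i,a_j,a_l)$ lies in $K$ and in all the last terms, a contradiction.

*Case 3: both last steps have type (a), and $I'=\{i,j\}$.* Intersect a chain from $A'$ to $K$ with $C_i^-\cap C_j^-$. This gives a chain $X_0\supseteq X_1\supseteq\cdots$ whose terms all contain $a_i$ and $a_j$. The nonempty set $N=C_i\cap C_j$ 3-absorbs $X_0$.

Suppose $a\in N\cap X_n$. If $X_{n+1}$ has type (a), then $f(a,a_i,a_j)\in N\cap X_{n+1}$. If it has type (q), its map is surjective on the 3-absorbing set $N\cap X_n$, so again $N$ meets $X_{n+1}$. By induction $N$ meets $K$, a contradiction. ∎

**Corollary 3.7.** Let $P\le\prod_{i\in J}A_i$ be subdirect. Let $t_i\in A_i$ be stable, and suppose every pair $(t_i,t_j)$ occurs in a member of $P$. Then $P$ has a ternary polynomial $w$ whose action on each $A_i$ satisfies
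$$w(t_i,z,z)=w(z,z,t_i)=t_i\qquad(z\in A_i).$$

*Proof.* Let $A$ be the algebra of ternary polynomials of $P$. Take the evaluations at the triples $(t_i,z,z)$ as the first family of homomorphisms, and those at $(z,z,t_i)$ as the second. Constant polynomials show that these maps are surjective and that the required fibres meet pairwise. The projection $x_1$ lies in all fibres of the first family, and $x_3$ lies in all those of the second. Finally, $x_1\mathrel\beta x_2\mathrel\alpha x_3$. Apply Proposition 3.6. ∎

## 4. Systems and formal solutions

A *system* on $V$ consists of algebras $D_y$ and nonempty relations $R_J\le\prod_{y\in J}D_y$ for $1\le|J|\le5$. We require $R_{\{y\}}=D_y$ and $\mathrm{pr}_I R_J=R_I$ for nonempty $I\subseteq J$.

A *graph* $G$ is a set of two-element subsets of $V$. A *solution of $G$* is an assignment $s\in\prod_yD_y$ with $s_e\in R_e$ for every $e\in G$. We write $G[W]$ for the set of edges inside $W$.

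### Cells

For $W\subseteq V$, join $(y,a)$ to $(z,b)$ when $y,z\in W$ are distinct and $(a,b)\in R_{yz}$. Call the connected components the *cells* of $W$. For $J\subseteq W$, each tuple of $R_J$ lies in one cell. Let $\lambda_J^W$ be the relation of lying in the same cell. It is a congruence of $R_J$, and
$$\lambda_J^W=\bigvee_{y\in W}\lambda_J^{J\cup\{y\}}.\tag{4.1}$$

To see this, fix $x\in J$. For each $y\ne x$, having a common $R_{xy}$-neighbour is a reflexive, symmetric, compatible relation on $D_x$. Every pair in $R_{yz}$ extends to $x$. So the cells cut $D_x$ into the classes of the equivalence generated by these relations. This is a congruence, and $\lambda_J^W$ is its preimage in $R_J$.

A cell $K$ therefore gives subalgebras $K_y\le D_y$. Restricting the relations to them gives a system $R^K$ on $W$. We put
$$\theta_J^W=[\lambda_J^W,\lambda_J^W].$$

### Formal solutions

Let $\mathcal V$ be a variety generated by a nontrivial finite algebra whose only operation is a Mal'cev operation $m$. Let $\widehat D_y$ be the free $\mathcal V$-algebra on the *set* $D_y$. It is finite. For $R\subseteq\prod_{y\in J}D_y$, let $\widehat R$ be the closure of $R$ under $m$ in $\prod_{y\in J}\widehat D_y$.

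Any operation $g:D_y^r\to D_y$ extends to an operation $\widehat g$ on $\widehat D_y$. Extend it one argument at a time, from last to first, each time as an $m$-homomorphism in that argument. The same induction shows that, for operations applied coordinatewise,
$$g(R_1,\dots,R_r)\subseteq R\quad\Longrightarrow\quad \widehat g(\widehat R_1,\dots,\widehat R_r)\subseteq\widehat R.\tag{4.2}$$
Equip $\widehat D_y$ with $m$ and the extensions of all basic operations of $D_y$. Each $\widehat R_J$ is then a subdirect subalgebra of $\prod_{y\in J}\widehat D_y$.

A *formal solution* of $G$ over $\mathcal V$ is a tuple $\xi\in\prod_y\widehat D_y$ with $\xi_e\in\widehat R_e$ for all $e\in G$.

A tuple $t\in R_J$ is *$G$-plausible* if, for every such $\mathcal V$, some formal solution has $\xi_J=t$. The graph $G$ is *$k$-full* if all tuples of all $R_J$ with $|J|\le k$ are $G$-plausible. *Full* means 4-full. The empty graph is full, and subgraphs of full graphs are full.

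**Lemma 4.1.**

1. The $G$-plausible tuples form a subuniverse of $R_J$. It contains every tuple of $R_J$ that extends to a solution of $G$.
2. If $G-e$ is full for some edge $e$, then $G$ is 2-full.
3. Let $H$ be a 1-full graph on $W$, and let $K$ be a cell of $W$. Every $H$-plausible tuple of $R_J^K$ is also $H$-plausible in the system $R^K$.

*Proof.* Part (1) follows from (4.2).

(2) Extend $t\in R_J$, where $|J|\le2$, to $R_{J\cup e}$, and then to a formal solution of $G-e$. This formal solution also satisfies $e$.

(3) Fix $\mathcal V$ and adjoin a point $\infty$ to each $\widehat K_y$. Let $m$ return $\infty$ when exactly one or three arguments are $\infty$. When exactly two are, let it return the remaining argument. This is a Mal'cev operation, and it preserves each $\widehat{R_e^K}\cup\{(\infty,\infty)\}$.

Extend the given tuple to a formal solution over the variety generated by these enlarged algebras. Apply the homomorphisms that fix $K_y$ and send $D_y\setminus K_y$ to $\infty$. On each connected component of the graph $(W,H)$, the result is $\infty$ everywhere or nowhere. On components meeting $J$, it is nowhere $\infty$.

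For each other component, use 1-fullness to repeat the construction with a value in $K_y$ at one of its vertices $y$. Combine the resulting assignments. ∎

## 5. Computing actual solutions

**Lemma 5.1.** There is a polynomial-time procedure EXTEND with the following behaviour. Its input is a system, a graph $G$, a set $\Sigma$ of solutions of $G$, and $t\in R_J$ with $|J|\le4$. It either fails or returns a solution of $G$ extending $t$. It succeeds whenever:

- $G$ is 2-full;
- every stable tuple of every $R_I$ with $|I|\le2$ extends to a member of $\Sigma$;
- $t$ is stable and $G$-plausible.

*Proof.* Let $P$ be the algebra generated by $\Sigma$. We do not list $P$, but we compute its unary and binary projections $P_y$ and $P_e$. Fail unless $t_i\in P_i$ for all $i\in J$.

Represent a polynomial of $P$ of arity at most three by its tables on the sets $P_y$. We can search in polynomial time for one with a bounded number of prescribed entries, or equalities between entries. To do so, close the corresponding entries of the projections and of the constants from $\Sigma$ under the basic operations. Keep one witnessing family of tables for each tuple generated.

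*Step 1: a minimal retraction.* Say that a unary polynomial *fixes $t$* if it fixes each $t_i$. We maintain such a polynomial $\varepsilon$ with $\varepsilon^2=\varepsilon$, starting with the identity. Put $U_y=\varepsilon(P_y)$.

If a polynomial $\pi$ fixing $t$ identifies two elements of some $U_y$, replace $\varepsilon$ by the idempotent power of $\varepsilon\pi\varepsilon$. This decreases $\sum_y|U_y|$. When the process stops, we have:

$(*)$ For every polynomial $\pi$ fixing $t$, the map $\varepsilon\pi$ permutes every $U_y$.

If a ternary polynomial $w$ satisfies $w(t,t,t)=t$, then $\rho(x)=\varepsilon w(x,x,x)$ permutes every $U_y$. Its inverse on these sets is a power of $\rho$. We call $\rho^{-1}\varepsilon w$ the *normalization* of $w$. It is a polynomial that restricts to an idempotent operation on each $U_y$.

*Step 2: a Mal'cev polynomial exists.* Assume the three conditions. By Lemma 3.3(1),(3), each $t_i$ is stable in $P_i$. Each pair $(t_i,t_j)$ is stable in $R_{ij}$ and so occurs in $P$.

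Apply Corollary 3.7 to $\mathrm{pr}_JP$, lift the constants to $P$, and normalize. The resulting $w$ still satisfies $w(t_i,z,z)=w(z,z,t_i)=t_i$. By $(*)$, for every $z\in\varepsilon(P)$ the maps
$$L_z=w(\cdot,z,z),\qquad M_z=w(z,z,\cdot)$$
permute every $U_y$. Both fix $z_y$, and every element of $U_y$ is such a $z_y$. The inverses can be written as one fixed power, independent of $z$. Hence
$$(x_1,x_2,x_3)\longmapsto w\big(L_{x_2}^{-1}(x_1),\,x_2,\,M_{x_2}^{-1}(x_3)\big)$$
is a polynomial that restricts to a Mal'cev operation on every $U_y$.

*Step 3: computing one.* For $\omega=(y,a,b)$ with $a,b\in U_y$, call $\nu$ *left at $\omega$* if $\nu(a,b,b)=a$ on $U_y$. Call it *right at $\omega$* if $\nu(b,b,a)=a$.

For each pair $\omega=(y,a,b)$ and $\omega'=(y',a',b')$, search for a polynomial that is left at $\omega$, right at $\omega'$, and whose diagonal fixes $t$, $a$ and $a'$. Normalize it. Fail if some search fails. By Step 2, this does not happen under the three conditions.

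Fix $\omega'$. Suppose $\mu$ is idempotent on the sets $U_y$, right at $\omega'$, and left at some set of triples. To add $(y,a,b)$ to that set, choose $\nu$ left at $(y,a,\mu(a,b,b))$ and right at $\omega'$. Replace $\mu$ by
$$\nu\big(x_1,\mu(x_1,x_2,x_2),\mu(x_1,x_2,x_3)\big).$$
For each $\omega'$ we thus obtain an operation that is left everywhere and right at $\omega'$.

Now add the right identities one at a time. To add $(y,a,b)$, choose $\nu$ left everywhere and right at $(y,a,\mu(b,b,a))$, and replace $\mu$ by
$$\nu\big(\mu(x_1,x_2,x_3),\mu(x_2,x_2,x_3),x_3\big).$$
After polynomially many compositions of tables, we have a polynomial $\mu$ that is Mal'cev on every $U_y$.

*Step 4: solving.* Use (F4) to search for $s\in\prod_yU_y$ with
$$s_J=t,\qquad s_e\in P_e\quad(e\in G).\tag{5.1}$$
These constraints are preserved by $\mu$. Any such $s$ is a solution of $G$, since $P_e\subseteq R_e$ for $e\in G$.

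It remains to show that (5.1) is satisfiable under the three conditions. Choose $\mathcal V$ containing all the algebras $(U_y;\mu)$. Take a formal solution $\xi^0$ extending $t$. By 2-fullness, take formal solutions $\xi^1,\dots,\xi^N$ such that each tuple of each $R_I$ with $|I|\le2$ is extended by one of them.

Let $F\in\mathcal K$ be free on $x_0,\dots,x_N$. For $i\in J$, consider all lists $(a_0,\dots,a_N)$ that contain every element of $D_i$ and have $a_0=t_i$. Each defines a surjection $F\to D_i$ sending $x_0$ to $t_i$. By Lemma 3.3(2), some stable $g\in F$ is sent to $t_i$ by all these maps, for all $i\in J$. Regard $g$ as a term operation and put
$$\xi=\widehat g(\xi^0,\dots,\xi^N).$$
By (4.2), $\xi_J=t$.

Let $e\in G$. Evaluation at a list containing every element of $R_e$ is a surjection $F\to R_e$. It sends $g$ to a stable tuple, which lies in $P_e$. So (4.2) also gives $\xi_e\in\widehat{P_e}$.

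Finally, extend $\varepsilon:P_y\to U_y$ arbitrarily to $D_y$, and then to an $m$-homomorphism $\widehat D_y\to(U_y;\mu)$. The image of $\xi$ satisfies (5.1), because $\varepsilon$ and $\mu$ preserve every $P_e$. ∎

**Proposition 5.2.** There is a polynomial-time procedure FIND that, given a system and a graph $G$, outputs a set of solutions of $G$. If all proper subgraphs of $G$ are full, then every stable $G$-plausible tuple of every $R_J$ with $|J|\le4$ extends to an output solution.

*Proof.* Order the edges $e_1,\dots,e_n$ and let $G_j=\{e_1,\dots,e_j\}$. Let $\Sigma_0$ consist of one assignment extending each tuple of each $R_I$ with $|I|\le2$.

At stage $j=0,\dots,n$, run EXTEND on $G_j$, $\Sigma_j$ and each $t\in R_J$ with $|J|\le4$. Let $O_j$ be the set of results. For $j<n$, let $\Sigma_{j+1}$ consist of the members of $O_j$ that satisfy $e_{j+1}$. Output $O_n$. All these sets have polynomial size.

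Assume all proper subgraphs of $G$ are full. Then every $G_j$ is 2-full, by Lemma 4.1(2). We show by induction that each $\Sigma_j$ satisfies the second condition of Lemma 5.1.

Let $j<n$, and let $r\in R_I$ be stable, with $|I|\le2$. By Lemma 3.3(2), it extends to a stable $t\in R_{I\cup e_{j+1}}$. Since $G_j$ is full, EXTEND succeeds on $t$. Its result belongs to $\Sigma_{j+1}$ and extends $r$. This completes the induction. Now apply Lemma 5.1 at stage $n$. ∎

## 6. Minimal obstructions

A *minimal obstruction* is a graph that is not full but whose proper subgraphs are all full.

**Proposition 6.1.** Let $G$ be a minimal obstruction, and let $W$ be the set of vertices of its edges. For $J\subseteq W$ with $1\le|J|\le4$, let $E_J$ be the set of $G$-plausible tuples of $R_J$. Then some $E_J$ is proper, and every $E_J$ is a union of $\theta_J^W$-classes.

*Proof.* By Lemma 4.1(2), $G$ is 2-full, so it has formal solutions. Their values outside $W$ can be changed freely. Since $G$ is not full, some $E_J$ with $J\subseteq W$ is proper.

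We first show that every vertex of $W$ has degree at least two. Suppose $e=\{y,z\}$ is the only edge at $y$, and let $t\in R_I$ with $|I|\le4$.

- If $y\notin I$, extend $t$ to a formal solution of $G-e$, and change its value at $y$ to satisfy $e$.
- If $y\in I$, extend $t$ to $t'\in R_{I\cup\{z\}}$. Take a formal solution of $G-e$ agreeing with $t'$ on $(I\cup\{z\})\setminus\{y\}$, and give $y$ the value $t_y$.

So $G$ would be full, a contradiction.

Now fix $J$ and $\mathcal V$. Let $T$ be the algebra of formal solutions of $G$, and put $Q=\mathrm{pr}_JT$. Let $B\le\prod_{y\in J}\widehat D_y$ be generated by $Q\cup R_J$. Let $T_e$ consist of the formal solutions of $G-e$ whose restriction to $J$ lies in $B$. Since $G-e$ is full, $T_e$ projects onto $B$.

Define a congruence $\sigma$ of $B$ by letting $a\mathrel\sigma b$ when $r(a)\in Q\Leftrightarrow r(b)\in Q$ for all unary polynomials $r$. Then $Q$ is a union of $\sigma$-classes.

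**Claim.** Let $y\in e\in G$. Let $g,g'$ be formal assignments with $g_y=g'_y$, and let $\mathbf h,\mathbf h'$ be tuples of members of $T_e$. Assume one of the following:

- **(i)** $g,g'\in T$;
- **(ii)** $g,g'\in T_{e'}$ for another edge $e'$ at $y$, and $\mathbf h_y=\mathbf h'_y$.

For a polynomial $p$ of $B$, lift its constants to $T_e$ and put
$$X=m\big(p(g,\mathbf h),p(g,\mathbf h'),p(g',\mathbf h')\big),\qquad Y=p(g',\mathbf h).$$
Then $X_J\mathrel\sigma Y_J$.

*Proof of the claim.* Take a unary polynomial $r$ of $B$ and lift its constants to $T_e$. For $s\in T$, put $u=m(r(X),r(Y),s)$. We show that $u\in T$. It satisfies all edges other than $e$ and, in case (ii), $e'$, because all its inputs do.

To check $e$, change the $y$-coordinates of $\mathbf h$, $\mathbf h'$ and the constants so that they satisfy $e$. This is possible because $\widehat R_e$ is subdirect. Since $g_y=g'_y$, we have $X_y=Y_y$, and hence $u_y=s_y$, both before and after the change. So $u$ is unchanged. All its inputs now satisfy $e$, and therefore $u$ does.

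To check $e'$ in case (ii), change only $g_y$ and $g'_y$ instead. This time $X_y=Y_y$ follows from $\mathbf h_y=\mathbf h'_y$.

If $r(Y_J)\in Q$, choose $s$ with $s_J=r(Y_J)$. Then $r(X_J)=u_J\in Q$. Interchanging $X$ and $Y$ gives the converse. This proves the claim.

The claim gives the term condition: if $p(g,\mathbf h)_J\mathrel\sigma p(g,\mathbf h')_J$, then $p(g',\mathbf h)_J\mathrel\sigma p(g',\mathbf h')_J$.

Let $\zeta$ be the preimage in $B$ of the centre of $B/\sigma$, so that $[\zeta,1]\le\sigma$. Case (i) shows that $g_J\mathrel\zeta g'_J$ whenever $g,g'\in T$ agree at some vertex of $W$.

Fix $x\in J$, and let $\eta$ be the kernel of $B\to\widehat D_x$. Case (ii), with two edges at $x$, shows that $[\eta,\eta]\le\sigma$. Since $B$ has a Mal'cev term,
$$[\eta\vee\zeta,\eta\vee\zeta]\le[\eta,\eta]\vee[\zeta,1]\le\sigma.$$

For $y\in W$ and $a\in D_y$, choose $g\in T$ with $g_y=a$. The class $g_J/\zeta$ depends only on $(y,a)$. By 2-fullness it is the same for adjacent pairs $(y,a)$ and $(z,b)$, so it is constant on each cell. Every $t\in R_J$ is $\eta$-related to $g_J$ for some $g\in T$ with $g_x=t_x$. Hence $\lambda_J^W\subseteq\eta\vee\zeta$.

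Polynomials of $R_J$ are restrictions of polynomials of $B$, so the term condition passes to $R_J$ and gives $\theta_J^W\subseteq\sigma$. Thus $Q\cap R_J$ is a union of $\theta_J^W$-classes. So is $E_J$, the intersection of these sets over all $\mathcal V$. ∎

## 7. A short list of congruences

There are exponentially many possible sets $W$. The next result reduces the search to polynomially many.

**Proposition 7.1.** Given a finite idempotent Taylor algebra $A$, one can compute in polynomial time a set $Z(A)$ of congruences with the following property. If $\lambda$ is a congruence and a subuniverse $E$, possibly empty, misses a class of $[\lambda,\lambda]$, then $E$ misses a class of $[\zeta,\zeta]$ for some $\zeta\in Z(A)$ with $\lambda\subseteq\zeta$.

*Proof.* For a prime $q\le|A|$, let $\Lambda$ be the $\mathbb F_q$-vector space with basis $A$. Extend the basic operations multilinearly. An *ideal* is a subspace invariant under the translations $x\mapsto g(a_1,\dots,x,\dots,a_r)$, where $g$ is basic and $a_i\in A$. For ideals $I,I'$, let $II'$ be the span of the values of basic operations with one argument in $I$ and another in $I'$.

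For a composition factor $M=I'/I$, let $C(M)$ be the largest ideal $C$ with $CI'\subseteq I$. It can be computed by linear algebra. The defining condition says that certain linear combinations of translations vanish on $M$. So $C(M)$ depends only on the isomorphism type of $M$ as a module over the translations. By Jordan–Hölder and (F5), we can list all the ideals $C(M)$.

Let $Z(A)$ consist of the congruences
$$\{(a,b):a-b\in C(M)\cap C(M')\},\tag{7.1}$$
for all such primes $q$ and all composition factors $M,M'$.

*Passing to linear algebra.* Put $\theta=[\lambda,\lambda]$. Let $K$ be a $\lambda$-class containing a $\theta$-class missed by $E$. We define a nonzero function $\psi:A\to\mathbb F_q$ that vanishes on $E$ and outside $K$.

- If $E\cap K$ is empty, take $q=2$ and the indicator function of $K$.
- Otherwise, by (F3), $(E\cap K)/\theta$ is a proper subgroup of $K/\theta$ for a suitable zero. Take a nonzero homomorphism from the quotient group to some $\mathbb F_q$.

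Extend $\psi$ linearly to $\Lambda$. Let $I_0$ be the span of the elements
$$p(a,b)-p(a',b)-p(a,b')+p(a',b'),$$
where $p$ is a binary polynomial of $A$, $a\mathrel\lambda a'$ and $b\mathrel\lambda b'$. It is an ideal, and $\psi$ vanishes on it by (F3). The ideal $N=\mathrm{span}\{a-a':a\mathrel\lambda a'\}$ satisfies $NN\subseteq I_0$. The subalgebra $L=\mathrm{span}\,E$ satisfies $L+I_0\ne\Lambda$.

*A maximal quotient.* Choose an ideal $I\supseteq I_0$ maximal with $L+I\ne\Lambda$. Work modulo $I$, keeping the same letters. Now $L$ is proper, and $L+M=\Lambda$ for every nonzero ideal $M$. In particular, $L$ contains no nonzero ideal.

Let $M$ be a minimal ideal. Then $L\cap C(M)$ is an ideal: expand the other arguments of an operation using $\Lambda=L+M$, and note that the terms involving $M$ vanish. Therefore $L\cap C(M)=0$. If $C(M)$ contains a minimal ideal $M'$, then $L+M'=\Lambda$ forces $C(M)=M'$. So $C(M)$ is zero or minimal.

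If $C(M)$ is $0$ or $M$, put $M'=M$. Otherwise put $M'=C(M)$. In that case $M\subseteq C(M')$, so $C(M')=M$. In all cases $C=C(M)\cap C(M')$ satisfies $CC=0$.

Each minimal ideal is contained in $N$ or meets it trivially. Since $NN=0$, in either case its product with $N$ is zero. Thus $N\subseteq C$, and the congruence $\zeta$ in (7.1) contains $\lambda$.

Since $CC=0$, every polynomial is affine on each product of cosets of $C$. Hence $[\zeta,\zeta]$ is contained in the kernel of the map from $A$ to our quotient space. The image of $A$ spans this space and the image of $E$ does not. So $E$ misses a class of the kernel, and therefore a class of $[\zeta,\zeta]$. ∎

## 8. The algorithm

For a graph $G$ and sets $J\subseteq W$ with $|J|\le4$, define $\Phi(G,J,W)$ as follows. Run FIND on $G[W]$ in the system $R^K$, for each cell $K$ of $W$. Take the union of the $\theta_J^W$-classes of $R_J$ that contain $s_J$ for some output $s$. This takes polynomial time.

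**Lemma 8.1.** Suppose all proper subgraphs of $G[W]$ are full. Then $\Phi(G,J,W)$ contains every $\theta_J^W$-class that consists of $G[W]$-plausible tuples. In the setting of Proposition 6.1, $\Phi(G,J,W)=E_J$.

*Proof.* Such a class lies in $R_J^K$ for some cell $K$. The quotient of $R_J^K$ by $\theta_J^W$ is abelian. By Lemma 3.3(2),(4), the class contains a stable point $t$ of $R_J^K$.

By Lemma 4.1(2),(3), $t$ is plausible in $R^K$, and the proper subgraphs of $G[W]$ are full there. So FIND outputs a solution extending $t$.

In the setting of Proposition 6.1, $E_J$ is a union of classes, so this gives $E_J\subseteq\Phi$. The reverse inclusion holds because tuples extending to solutions are plausible. ∎

**Lemma 8.2.** Fullness of a graph is decidable in polynomial time.

*Proof.* For each $J$ with $|J|\le4$ and each $\zeta\in Z(R_J)$, put
$$W(J,\zeta)=\{y\in V:\lambda_J^{J\cup\{y\}}\subseteq\zeta\}.$$
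Whenever $J\subseteq W(J,\zeta)$, test whether $\Phi(G,J,W(J,\zeta))=R_J$. If $G$ is full, all tests succeed by Lemma 8.1.

Suppose $G$ is not full. It contains a minimal obstruction $G'$, with vertex set $W'$. By Proposition 6.1, for some $J\subseteq W'$ the subuniverse $E$ of $G'$-plausible tuples misses a $\theta_J^{W'}$-class. Proposition 7.1 gives $\zeta\in Z(R_J)$ such that $\lambda_J^{W'}\subseteq\zeta$ and $E$ misses a $[\zeta,\zeta]$-class.

Put $W=W(J,\zeta)$. By (4.1), $W\supseteq W'$ and $\lambda_J^W\subseteq\zeta$. So $E$ misses a $\theta_J^W$-class. Every solution of $G[W]$ satisfies $G'$, so that class is not in $\Phi(G,J,W)$. This test fails. ∎

**Proof of Theorem 1.** For $|J|\le5$, start with the relation $R_J$ of assignments to $J$ that satisfy the input constraints inside $J$. Repeat the following steps.

1. For $I\subseteq J$, intersect $R_I$ with $\mathrm{pr}_IR_J$, and $R_J$ with the preimage of $R_I$, until nothing changes. If a relation is empty, report that there is no solution. Otherwise replace each $D_y$ by $R_{\{y\}}$, obtaining a system.
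2. Test whether the complete graph on $V$ is full. If it is, run FIND on it and return an output solution.
3. Otherwise delete edges one at a time as long as the graph remains non-full. This gives a minimal obstruction $G$, with vertex set $W$.
4. Compute $E_J=\Phi(G,J,W)$ for all $J\subseteq W$ with $|J|\le4$, and replace each such $R_J$ by $E_J$.

By Lemma 4.1(1), the relations remain subuniverses and contain the restrictions of every solution of the input. So a negative answer is correct.

In step 2, FIND has an output by Proposition 5.2, since stable points exist. That output satisfies the input constraints.

Step 4 deletes a tuple, by Proposition 6.1. There are polynomially many tuples, and each round takes polynomial time. ∎

**Proof of Corollary 2.** Let $s$ be the Siggers polymorphism and put $u(x)=s(x,x,x,x)$. Choose $n\ge1$ with $u^{2n}=u^n$. Then $u^n$ retracts $\mathbb B$ onto $U=u^n(B)$, and $u^{2n-1}s$ is an idempotent Siggers polymorphism of the retract. An idempotent Siggers operation is a Taylor operation.

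Create one variable for each constraint of the instance. Its domain is the algebra of tuples over $U$ that satisfy the constraint and respect its repeated variables. Reject if a domain is empty. Require each two of the new variables to agree on their shared original variables. Theorem 1 now gives (1).

For (2), fix a Siggers polymorphism in advance. For (3), find one by trying all $|B|^{|B|^4}$ operations. ∎

## 9. The Chinese Remainder dichotomy

**Proof of Theorem 3(1).** If $\mathcal U$ has a Taylor term, use the reduct of $A$ to that term. In the idempotent case, use $A$ itself. Consider the CSP with constraints $(x_i,x_j)\in\theta_i\vee\theta_j$.

Consider all $j\ge2$ and $a,b\in A$ such that
$$a/\theta_1\cap\dots\cap a/\theta_{j-1}\cap b/\theta_j=\varnothing.$$
For each, use Theorem 1 to test for a solution with $x_1=\dots=x_{j-1}=a$ and $x_j=b$. Any such solution shows that the congruences are not a Chinese Remainder tuple.

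Conversely, let $(a_1,\dots,a_k)$ be compatible, with $\bigcap_i a_i/\theta_i$ empty. Choose the least $j$ for which the first $j$ classes have empty intersection, and choose $a$ in the first $j-1$ classes. Replacing $a_1,\dots,a_{j-1}$ by $a$ preserves compatibility. So one of the tests finds a solution. ∎

**Proof of Theorem 3(2).** Membership in coNP is clear. We reduce graph 3-colourability to the complement of CRT.

*Algebraic input.* By tame congruence theory [13, Theorems 2.8, 5.6 and 9.6], $\mathcal U$ contains a finite algebra $B$ with a minimal congruence $\beta$ of type 1. Choose a minimal set $U$ and a trace $N$. Thus $N$ is the intersection of $U$ with a $\beta$-class, $|N|\ge2$, and the following hold.

- **(H1)** If a unary polynomial $g$ is not constant on $N$, some unary polynomial $q$ satisfies $q(B)\subseteq U$ and $qg=\mathrm{id}$ on $U$.
- **(H2)** For a polynomial $p$ with arguments in $N$, the equality $p(a,\mathbf c)=p(b,\mathbf d)$ implies $p(a,\mathbf e)=p(b,\mathbf e)$ for all $\mathbf e$ over $N$.

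For a finite set $X$, let $A(X)\le B^{N^X}$ be the algebra of restrictions of polynomials to $N^X$. It belongs to $\mathcal U$. A map $\pi:X\to X'$ induces a homomorphism $A(X)\to A(X')$, $p\mapsto\pi p$, by substitution of variables.

Let $\mathrm{ess}\,p$ be the set of variables on which $p$ depends. Then
$$p(u)=p(v)\iff u,v\text{ agree on }\mathrm{ess}\,p.$$
Indeed, suppose $p(u)=p(v)$ and $u_x\ne v_x$. By (H2), every unary specialization in $x$ is non-injective on $N$. By (H1), it is constant there.

This has three consequences.

- **(E1)** $|\mathrm{ess}\,p|\le\log_2|B|$. If $p$ takes values in $N$, then $|\mathrm{ess}\,p|\le1$.
- **(E2)** $\mathrm{ess}(\pi p)=\pi(\mathrm{ess}\,p)$.
- **(E3)** If $\pi$ is injective on $Y$, it maps $\{p:\mathrm{ess}\,p\subseteq Y\}$ bijectively onto $\{p':\mathrm{ess}\,p'\subseteq\pi(Y)\}$.

By (E1), $A(X)$ can be constructed in time polynomial in $|X|$.

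For an equivalence $\theta$ on $X$, let $\tilde\theta$ be the kernel of $A(X)\to A(X/\theta)$. It is generated by the pairs of coordinate functions with $\theta$-related indices, as one sees by replacing variables with class representatives. Hence $\theta\mapsto\tilde\theta$ preserves joins.

*The gadget.* Let $\Gamma$ be a simple graph with at least one edge. List its edges as $e_1,\dots,e_k$, repeating each edge $2|B|^{|B|}+5$ times. An *item* is a pair $(i,a)$, where $a$ is a proper 3-colouring of $e_i$.

Let $S$ consist of the sets $\{(i,a),(j,b)\}$ with $i\ne j$ and with $a,b$ agreeing on common vertices. Such a set *uses* $i$ and $j$. Two elements of $S$ are $\theta_i$-related if they are equal or share an item with index $i$. The $\theta_i$-classes are the *item classes* $[i,a]$ and the singletons of elements not using $i$.

For $i\ne j$, the definition gives:

- **(G1)** An element using neither $i$ nor $j$ is a singleton class of $\theta_i\vee\theta_j$.
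- **(G2)** The other classes of $\theta_i\vee\theta_j$ correspond to the induced colourings of $e_i\cap e_j$.
- **(G3)** If $e_i=e_j$, then $\theta_i\vee\theta_j$ agrees with $\theta_j$ on elements not using $i$.

The reduction outputs $A(S)$ and $\tilde\theta_1,\dots,\tilde\theta_k$. Call a family $p_i\in A(S/\theta_i)$ *compatible* if $p_i,p_j$ always have the same image in $A(S/(\theta_i\vee\theta_j))$. The output is a Chinese Remainder tuple exactly when every compatible family comes from one $p\in A(S)$.

*Suppose $\Gamma$ is 3-colourable.* Let $a_i$ be the restriction of a colouring to $e_i$, and let $p_i$ be the coordinate function of $[i,a_i]$. This family is compatible by (G2). If it came from $p$, then by (E2) an essential variable of $p$ would use all $k$ indices. That is impossible.

*Suppose $\Gamma$ is not 3-colourable.* We first show that any family of classes $x_i\in S/\theta_i$ that is compatible modulo the joins has a common element.

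The $x_i$ cannot all be item classes, since (G2) would give a colouring. So some $x_i$ is $\{z\}$, where $z$ does not use $i$. By (G1), $x_l=\{z\}$ for every $l$ not used by $z$.

Let $z$ use $j$. If $x_j=\{z'\}$ with $z'$ not using $j$, an index used by neither element would give $z=z'$. So $x_j$ is an item class. Compare it with $x_l=\{z\}$, where $e_l=e_j$ and $z$ does not use $l$. By (G2), $z\in x_j$, as required.

Now let $(p_i)$ be compatible. The $p_i$ agree when all their variables are identified, so their values lie in one $\beta$-class. Given $x\in\mathrm{ess}\,p_i$, fix the other variables and apply (H1). We get a unary polynomial $q$ that maps this $\beta$-class into $N$ and for which $qp_i$ depends on $x$.

By (E1) and (E2), every $qp_j$ has exactly one essential variable, and these variables form a compatible family of classes. Choose a common element $z_q\in S$. Let $Y$ be the set of the elements $z_q$ obtained in this way. Then $|Y|\le|B|^{|B|}$, and $\mathrm{ess}\,p_i\subseteq Y/\theta_i$ for every $i$.

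Call an index *fresh* if no member of $Y$ uses it. Every edge has a fresh copy. For fresh $i$, (E3) gives a unique $p^i\in A(S)$ that maps to $p_i$ and has $\mathrm{ess}\,p^i\subseteq Y$. By compatibility, (G1) and (E3), all these $p^i$ are the same element $p$.

For any other $j$, choose a fresh $i$ with $e_i=e_j$. Both $p_j$ and the image of $p$ in $A(S/\theta_j)$ have their essential variables in $Y/\theta_j$. They have the same image modulo $\theta_i\vee\theta_j$, so they are equal by (G3) and (E3). Thus the family comes from $p$.

The output is therefore a Chinese Remainder tuple if and only if $\Gamma$ is not 3-colourable. ∎
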